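\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\proj}{\mathbb P}
\newcommand{\pu}{{\mathbb P^1}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\Ol}{{\mathcal O}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pic}{Pic}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
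\numberwithin{equation}{section}

\begin{document}

\title[Connectedness theorems for Fano manifolds]{Connectedness and Barth--Larsen theorems for arbitrary Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $X$ be a complex Fano manifold of dimension $n \ge 1$; denote by $\iota$ its pseudoindex, {\em i.e.} the least anticanonical degree of a rational curve in $X$.\par
\medskip
Large linear subspaces are a basic source of large pseudoindex. A smooth variety $X \subset \proj^N$ of Picard number one which contains an $s$-plane with nef normal bundle is a Fano manifold with $\iota \ge s+1$. For $n \le 2s+1$ these varieties were classified by Sato \cite{Sa} and by Novelli and Occhetta \cite{NO}: apart from three families of threefolds, they are linear spaces, quadrics, Grassmannians of lines and their hyperplane sections. When $n$ is large compared with $\iota$ no such list is in sight. The question is then how much of the geometry of projective space a large pseudoindex forces on $X$.\par
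\medskip
Much of what is known about large subvarieties of $\proj^n$ rests on two results. One is the theorem of Barth and Larsen \cite{Ba,La}. The other is the connectedness theorem of Fulton and Hansen \cite{FH}, with its extension to higher homotopy, due to Deligne and to Fulton and Lazarsfeld \cite[\S 9]{FL}.\\
Versions for homogeneous spaces were proved by Hansen, Faltings, Sommese and Goldstein \cite{Ha,Fa,So,Go}, and refined under numerical assumptions on the subvarieties in \cite{De1,Pe}; see \cite{Lat} for spherical varieties and some other special ambient spaces. The proofs for homogeneous spaces depend on a transitive group action, or on the resulting positivity of the tangent bundle, and a Fano manifold has in general neither. For arbitrary Fano manifolds the closest result we know concerns divisors: by \cite{Ca}, if $\iota \ge 3$, then $H^2(X,\mathbb R) \to H^2(D,\mathbb R)$ is injective for every prime divisor $D$.\par
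\medskip
We show that both theorems hold on every Fano manifold, with $n+1$ replaced by the pseudoindex.

\begin{theorem}\label{main}
Let $X$ be a Fano manifold of dimension $n$ and pseudoindex $\iota$. Let $Z$ be a projective scheme of pure dimension $2n-c$, and let $\f\colon Z \to X \times X$ be a finite morphism whose image does not contain the diagonal $\Delta$.
\begin{enumerate}
\item If $c \le \iota-1$, then $\f^{-1}(\Delta)$ is not empty.
\item If $c \le \iota-2$ and $Z$ is irreducible, then $\f^{-1}(\Delta)$ is connected; if moreover $Z$ is normal, then $\pi_1(\f^{-1}(\Delta)) \to \pi_1(Z)$ is surjective.
\item If $Z$ is a local complete intersection, then, for $i \ge 1$, the map
$$\pi_i(Z,\f^{-1}(\Delta)) \longrightarrow \pi_i(X \times X,\Delta)$$
is bijective for $i<\iota-c$ and surjective for $i=\iota-c$.
\end{enumerate}
If the image of $\f$ contains $\Delta$, the same holds with $\iota-1$ in place of $\iota$.
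\end{theorem}

\begin{theorem}\label{barth}
Let $X$ be a Fano manifold of pseudoindex $\iota$, and let $A \subset X$ be a closed local complete intersection of pure codimension $a$. Then
$$\pi_i(X,A)=0 \qquad \text{for } i \le \iota-2a.$$
In particular, if $A$ is smooth and $2a \le \iota-3$, then $A$ is simply connected and $\pic(X) \to \pic(A)$ is an isomorphism.
\end{theorem}

Nothing is assumed on the normal bundle of $A$, on the Picard number of $X$, or on the existence of lines. For $X=\proj^n$ we get the classical ranges, so the bounds in (1)--(3) and in Theorem (\ref{barth}) cannot be improved in general. For particular manifolds, such as complete flag manifolds, the papers quoted above give better ones.\\
In Section (6) we deduce that two subvarieties of $X$ meet as soon as their codimensions add up to less than $\iota$. We also extend to all Fano manifolds theorems of Fulton and Hansen on immersions, of Gaffney and Lazarsfeld on branched coverings, and of Tango on maps to Grassmannians.\par
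\medskip
The proof has two independent parts. Theorem (\ref{main}) amounts to saying that low-dimensional families of paths in $X$, with endpoints constrained by $Z$, can be shrunk to constant paths. Under curvature assumptions this is done by Morse theory, as in \cite{SW}; we use rational curves instead.\par
\medskip
In Section (3) we consider the variety $W$ of triples $(f,t,\xi)$, where $f\colon \pu \to X$ sends $\infty$ to a fixed very general point, $t \in \C$, and $\xi \in Z$ lies over $(f(0),f(t))$. Rescaling the coordinate of $\pu$ makes $W$ an open piece of a cone, in which $\{t=0\}$ is a hyperplane section. What is missing from the cone is controlled by Mori's bend-and-break, and this is the only place where the pseudoindex enters. A Lefschetz theorem then pushes families of triples into $\{t=0\}$, where the two endpoints coincide. Trading the diagonal for a linear section is the idea of Deligne's proof for $\proj^n$ (see \cite{FL}); the cone we use is the analogue for $X$ of the spaces of based quasi-maps of \cite{FM}.\par
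\medskip
In Section (4) we show that a family of paths parametrized by a disc is homotopic to a family of arcs on rational curves. To move a point along a path we attach and smooth free curves, as in \cite{KMM}. These curves can only be chosen locally on the disc, so, where one of them is not needed, we slide it back towards the base point. This device is inspired by the stabilization of spaces of rational curves in \cite{Se,CJS}.

\section{Background material}

We work over $\C$, and topological notions refer to the classical topology. A pair $(V,V')$ is {\em $k$-connected} if, for $0 \le j \le k$, every map $(D^j,\partial D^j) \to (V,V')$ is homotopic relative to $\partial D^j$ to a map into $V'$. It is equivalent to allow homotopies through maps of pairs.

\subsection{Families of rational curves}

We write $\pu=\C \cup \{\infty\}$. A morphism $f\colon \pu \to X$ is {\em free} if $H^1(f^*T_X(-1))=0$, and {\em $2$-free} if $H^1(f^*T_X(-3))=0$. The $2$-free morphisms form a smooth open subscheme $\cH \subset \Hom(\pu,X)$, and the evaluation $\cH \to X$, $h \mapsto h(0)$, is smooth.\\
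A Fano manifold is rationally connected \cite[V.2.13]{Ko}, hence simply connected \cite[Corollary 4.18]{De2}, and each of its points lies on a very free curve \cite[IV.3.9]{Ko}. Composing with $w \mapsto w^2$ we get, for every $y \in X$, a morphism $h \in \cH$ with $h(0)=y$ and $h'(0)=0$.\par
\medskip
By \cite[Corollaire 5.1]{Ve}, for each of the countably many connected components $G$ of $\cH$ there is a dense Zariski open set $X_G \subset X$ over which the evaluation $G \to X$ is a topological fiber bundle. We fix a very general point $x \in X$. Then $x$ lies in every $X_G$ and, by \cite[II.3.11]{Ko}, every morphism $\pu \to X$ passing through $x$ is free.

\begin{definition}
A morphism $f\colon \pu \to X$ is {\em based} if $f(\infty)=x$.
\end{definition}

Since based morphisms are free, the scheme which parametrizes them is smooth, of dimension $\deg f^*(-K_X)$ at $f$. We will also use the following standard criterion.

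\begin{proposition}\cite[II.1.7]{Ko}\label{smooth}
Let $\cC \to S$ be a flat projective family of nodal curves, and let $\cD$ be a sum of sections which avoid the nodes. The restriction morphism
$$\Hom_S(\cC,X \times S) \longrightarrow \Hom_S(\cD,X \times S)$$
is smooth at every $u\colon \cC_b \to X$ such that $H^1(u^*T_X(-\cD_b))=0$.
\end{proposition}

\subsection{Submersions}

Let $p\colon M \to B$ be a submersion of $C^\infty$ manifolds. Choose a Riemannian metric on $B$ and a horizontal distribution on $M$. Lifting short geodesics horizontally gives a continuous map $\Theta$, from a neighborhood of the graph of $p$ in $M \times B$ to $M$, such that
\begin{equation}\label{theta}
p(\Theta(m,b))=b, \qquad \Theta(m,p(m))=m.
\end{equation}
An immediate consequence is the following

\begin{lemma}\label{micro}
Let $K$ be compact, let $u\colon K \to M$ be continuous, and let $b_\eta\colon K \to B$, $\eta \in [0,1]$, be a homotopy with $b_0=p \circ u$. Then, on some interval $0 \le \eta \le \eta_0$ with $\eta_0>0$, the homotopy lifts to a homotopy starting at $u$.
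\end{lemma}

\subsection{Lefschetz theorems}

We say that a scheme has {\em virtual dimension at least $v$} if it is locally defined, in a smooth variety of some dimension $M$, by at most $M-v$ equations.

\begin{theorem}\label{GM}
Let $V$ be a quasi-projective scheme, $\psi\colon V \to \proj^N$ a morphism with finite fibers and $L \subset \proj^N$ a non-empty linear subspace of codimension $l$. Assume that $\psi$ is proper over a Zariski open neighborhood of $L$.
\begin{itemize}
\item[(a)] If $V$ has virtual dimension at least $v$, then $(V,\psi^{-1}(L))$ is $(v-l)$-connected.
\item[(b)] If $V$ is normal and irreducible of dimension at least $v$, then $(V,\psi^{-1}(L))$ is $\min(1,v-l)$-connected.
\end{itemize}
\end{theorem}

Part (a) is \cite[Part II, Theorem 1.2]{GM}. Part (b) is \cite[Theorem 2.1]{FL} if $v>l$, and is a dimension count if $v=l$. The homotopy statements in these references concern the inverse image of a small tubular neighborhood of $L$. By properness, such inverse images are a fundamental system of neighborhoods of the compact algebraic set $\psi^{-1}(L)$. This set is a deformation retract of one of its neighborhoods, which gives the form above.\par
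\medskip
We need a version for weighted cones.

\begin{lemma}\label{cone}
Let $\C^*$ act diagonally on $\A^m$ with positive weights, and let $t$ be one of the coordinates. Let $B \subset \A^m$ be a closed invariant subset with $\dim (B \cap \{t=0\}) \le b$, where $b \ge 0$. Let $\psi\colon W \to \A^m \setminus B$ be a finite equivariant morphism, and put $W_0=\psi^{-1}(\{t=0\})$.
\begin{itemize}
\item[(a)] If $W$ has virtual dimension at least $v$, then $(W,W_0)$ is $(v-b-2)$-connected.
\item[(b)] If $W$ is normal and irreducible of dimension at least $v$, then $(W,W_0)$ is $\min(1,v-b-2)$-connected.
\end{itemize}
\end{lemma}

\begin{proof}
We can assume that $W \ne \emptyset$ and $k:=v-b-2 \ge 0$. Let $\C^*$ act on a second space $\C^m$ by scalars, and put
$$V=\big(W \times (\C^m \setminus 0)\big)/\C^*, \qquad V_0=\big(W_0 \times (\C^m \setminus 0)\big)/\C^*.$$
The pair $(V,V_0)$ is a Zariski locally trivial bundle over $\proj^{m-1}$ with fiber $(W,W_0)$, so it is enough to prove the assertions for $(V,V_0)$.\\
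Let $a_1,\dots,a_m$ be the weights and $e$ their product. The formula
$$(y,u) \longmapsto [y_1^{e/a_1}:\dots:y_m^{e/a_m}:u_1^e:\dots:u_m^e]$$
induces a morphism $\Psi\colon V \to \proj^{2m-1}$ with finite fibers; in particular $V$ is quasi-projective. As a set, $V_0$ is the inverse image of a coordinate hyperplane $H$. The morphism $\Psi$ is proper over the complement of the closed set $B'$ which is the image of $(B \times \C^m) \cup (\A^m \times 0)$, and $\dim (B' \cap H) \le b+m-1$.\\
A general linear subspace $L \subset H$ of codimension $b+m$ in $H$ is therefore disjoint from $B'$. It is not empty, because $\dim L=m-b-2 \ge k$.\par
\smallskip
In case (a), $V$ and $V_0$ have virtual dimension at least $v+m-1$ and $v+m-2$. We apply Theorem (\ref{GM}) to $V \to \proj^{2m-1}$ and to $V_0 \to H$. It shows that both $(V,\Psi^{-1}(L))$ and $(V_0,\Psi^{-1}(L))$ are $k$-connected, hence so is $(V,V_0)$.\\
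In case (b), the pair $(V,\Psi^{-1}(L))$ is $\min(1,k)$-connected. Every irreducible component of $V_0$ has dimension at least $v+m-2 \ge b+m$, so the closure of its image meets $L$. By properness the component itself meets $\Psi^{-1}(L)$, and the assertion follows.
\end{proof}

\section{A general construction}

In this section we attach to $Z$ a variety of rational curves and prove a Lefschetz theorem for it.\\
Let $\f\colon Z \to X \times X$ be finite, with $Z$ projective of pure dimension $2n-c$, and put $T=\{y \in X \mid (y,y) \in \f(Z)\}$. If $T \ne X$ we choose the very general point $x$ outside $T$. We set
$$k=\iota-1-c \quad \text{if } T \ne X, \qquad k=\iota-2-c \quad \text{if } T=X.$$
Let $R$ be a connected component of the scheme of non-constant based morphisms. It is smooth, and its dimension $d$ is the anticanonical degree of its members; thus $d \ge \iota$. Define
\begin{equation}\label{W}
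W=\{(f,t,\xi) \in R \times \A^1 \times Z \mid \f(\xi)=(f(0),f(t))\}, \qquad W_0=W \cap \{t=0\}.
\end{equation}
The group $\C^*$ acts on $W$ by $\lambda \cdot (f(z),t,\xi)=(f(z/\lambda),\lambda t,\xi)$.\par
\medskip
Embed $X$ in $\proj^N$ in such a way that $x=[1:0:\dots:0]$, and let $e$ be the degree of the members of $R$. Each of them is given by a unique tuple $p=(p_0,\dots,p_N)$ of polynomials without common roots, with $p_0$ monic of degree $e$ and $\deg p_i<e$ for $i>0$. In this way $R$ becomes a locally closed subvariety of the affine space $\A$ of all tuples satisfying these degree conditions. The action extends to $\A$ by $p(z) \mapsto \lambda^e p(z/\lambda)$, and its weights are positive.\\
A tuple $p \in \overline R \setminus R$ has common roots. We write it as $p=q\,p'$, where $q$ is the monic greatest common divisor. Then $p'$ defines a based morphism $f_p\colon \pu \to X$, possibly constant.

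\begin{lemma}\label{break}
If $p \in \overline R \setminus R$ has $r$ distinct common roots, then
$$\deg f_p^*(-K_X) \le d-r\iota.$$
\end{lemma}

\begin{proof}
Choose a smooth pointed curve $(C,o)$ and a morphism $C \to \overline R$ sending $o$ to $p$ and $C \setminus o$ into $R$. It gives a rational map $C \times \pu \dashrightarrow X$. The base locus of the defining linear system consists of the $r$ common roots on $o \times \pu$. As this locus is finite, the map is not defined at these points.\\
Resolve the map by blowing up points. Over each of the $r$ points at least one exceptional curve is not contracted, and its anticanonical degree is at least $\iota$. The strict transform of $o \times \pu$ is mapped by $f_p$. The whole fiber over $o$ has anticanonical degree $d$, and the inequality follows.
\end{proof}

\begin{proposition}\label{gc}
In the above setting:
\begin{itemize}
\item[(a)] if $Z$ is a local complete intersection, then $(W,W_0)$ is $k$-connected;
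\item[(b)] if $W'$ is the normalization of an irreducible component of $W$, and $W'_0$ is the inverse image of $W_0$, then $(W',W'_0)$ is $\min(1,k)$-connected.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\psi\colon W \to \A \times \A^1$ be the projection, and put
$$B=\overline{\psi(W)} \setminus (R \times \A^1).$$
The set $B$ is closed and invariant. Since $W$ is finite over $R \times \A^1$, it is finite over the complement of $B$. We claim that
\begin{equation}\label{bound}
\dim (B \cap \{t=0\}) \le b:=\begin{cases} d-\iota & \text{if } T \ne X,\\ d-\iota+1 & \text{if } T=X.\end{cases}
\end{equation}
We divide the points $(p,0) \in B$ into finitely many sets, according to the number $r \ge 1$ of common roots, to their multiplicities, to whether $0$ is one of them, and to the component $R'$ of the scheme of based morphisms which contains $f_p$. Within such a set, $p$ is determined by $f_p$ and by the roots. All based morphisms are free, so Lemma (\ref{break}) gives $\dim R' \le d-r\iota$. The set has therefore dimension at most
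$$r+d-r\iota \le d-\iota+1.$$
It remains to gain one unit when $T \ne X$. This is clear if $0$ is one of the roots. If it is not, then the evaluations at $0$ and at $t$ are defined and continuous near $(p,0)$, so $f_p(0) \in T$. This condition defines a proper closed subset of the irreducible variety $R'$. Indeed $R'$ is stable under the translations of $\C$, and any $f \in R'$ satisfies $f(z) \notin T$ for $|z|$ large, because $x \notin T$. The claim is proved.\par
\smallskip
The scheme $W$ is locally defined in $R \times \A^1 \times Z$ by $2n$ equations. Hence its components have dimension at least $v:=d+1-c$, and in case (a) it has virtual dimension at least $v$. Since $v-b-2=k$, we conclude by applying Lemma (\ref{cone}) to $W$ and to $W'$.
\end{proof}

\section{Replacing paths by rational curves}

The aim of this section is Proposition (\ref{lift}). Here we only use that $X$ is rationally connected. All families are understood to be continuous, and we fix a Riemannian metric on $X$.\\
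We start with the curves that will be attached.

\begin{lemma}\label{local}
There is a finite open cover $\mathfrak U$ of $X$ with the following property. For every $\e>0$ there are $\delta \in (0,\e)$ and, for each $U \in \mathfrak U$, a family
$$g_{\tau,y,y'} \in \cH, \qquad \tau \in [0,1], \quad y \in U, \quad \dist(y,y') \le \delta,$$
contained in one component of $\cH$, such that
\begin{itemize}
\item[(a)] $g_{\tau,y,y'}(0)=y$;
\item[(b)] $g_{\tau,y,y'}(\tau)=y'$ whenever $\tau=1$ or $y=y'$;
\item[(c)] $\dist(g_{\tau,y,y'}(w),y)<\e$ for $|w| \le 1$.
\end{itemize}
\end{lemma}

\begin{proof}
Given $y_0 \in X$, choose local coordinates at $y_0$ and $h_0 \in \cH$ with $h_0(0)=y_0$ and $h_0'(0)=0$. The map
$$(\mu,h) \longmapsto \Big(\mu,\ h(0),\ \frac{h(\mu)-h(0)}{\mu}\Big)$$
is holomorphic near $(0,h_0) \in \C \times \cH$. It is a submersion there, because $H^1(h_0^*T_X(-2))=0$. A local section gives morphisms $h_{\mu,y,v} \in \cH$ with
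$$h_{\mu,y,v}(0)=y, \qquad h_{\mu,y,v}(\mu)=y+\mu v,$$
for $\mu$ and $v$ in small closed balls around the origin and $y$ in the closure of a small ball $U$ around $y_0$. Finitely many such $U$ cover $X$. Put
$$g_{\tau,y,y'}(w)=h_{\lambda\tau,\,y,\,(y'-y)/\lambda}(\lambda w).$$
We first choose $\lambda>0$ so small that (c) holds, by uniform continuity. Then we choose $\delta$ so small that the formula is defined.
\end{proof}

From now on we fix $\e$ such that every ball of radius $3\e$ is contained in a member of $\mathfrak U$ and $3\e$ is smaller than the convexity radius of $X$. We also fix $\delta$ and the families $g_{\tau,y,y'}$.\\
The next lemma allows us to slide these curves along a ray of a based curve.

\begin{lemma}\label{slide}
Let $f$ be a based morphism with $f(0) \in U \in \mathfrak U$. There exist $\theta \in (0,\pi/2)$, $r_0>0$, an open set $O \subset [0,\infty] \times X$ and a family $q_{r,y} \in \cH$, $(r,y) \in O$, such that
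\begin{itemize}
\item[(a)] $O$ contains $[0,r_0) \times U$ and the points $(r,f(re^{i\theta}))$, $0 \le r \le \infty$;
\item[(b)] $q_{r,y}(0)=y$, and $q_{0,y}=g_{0,y,y}$ for $y \in U$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $G$ be the component of $\cH$ which contains the family attached to $U$. Since $f(\infty)=x \in X_G$, only finitely many points of $\pu$ are mapped outside $X_G$. So we can choose $\theta$ such that $\alpha(r):=f(re^{i\theta})$ lies in $X_G$ for $0<r \le \infty$. Choose $r_0$ with $\alpha([0,2r_0]) \subset U$. The lifting $r \mapsto g_{0,\alpha(r),\alpha(r)}$ of $\alpha|_{[0,2r_0]}$ extends to a lifting $\tilde\alpha\colon [0,\infty] \to G$ of $\alpha$, because $G$ is a fiber bundle over $X_G$.\\
For $y$ close to $\alpha(r)$ we define $m_{r,y} \in G$ as follows. If $r \ge 2r_0$ we put $m_{r,y}=\tilde\alpha(r)$. If $r \le 2r_0$ we put $m_{r,y}=g_{0,y^*,y^*}$, where $y^*=y$ for $r \le r_0$, and $y^*$ runs along the shortest geodesic from $y$ to $\alpha(r)$ as $r$ goes from $r_0$ to $2r_0$.\\
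Let $\Theta$ be the map (\ref{theta}) for the evaluation $G \to X$. Then $q_{r,y}:=\Theta(m_{r,y},y)$ is defined on a neighborhood of the graph of $\alpha$. It equals $g_{0,y,y}$ for $r<r_0$, and we extend it by this formula to $[0,r_0) \times U$.
\end{proof}

In the following statement the essential point is that $\delta$ does not depend on the family.

\begin{lemma}\label{move}
Let $K$ be a compact metric space and $(f_s)_{s \in K}$ a family of based $2$-free morphisms. Let $t\colon K \to [0,1]$ and $y\colon K \to X$ be continuous. Assume that $\dist(y(s),f_s(0)) \le \delta$ for all $s$, and that $y(s)=f_s(0)$ on a neighborhood of $t^{-1}(0)$. Then there is a family $(F_s)_{s \in K}$ of based $2$-free morphisms such that
$$F_s(0)=y(s), \qquad F_s(t(s))=f_s(t(s)),$$
and $\dist(F_s(z),f_s(z))<3\e$ for $z \in [0,1]$.
\end{lemma}

\begin{proof}
{\em Step 1. Subdivision of the problem.} Let $K'$ be the closure of the set where $y(s) \ne f_s(0)$; the function $t$ is positive on $K'$. For each $s \in K'$ we apply Lemma (\ref{slide}) to $f_s$ and to a member of $\mathfrak U$ containing the ball of radius $3\e$ around $f_s(0)$. By compactness we get compact sets $K_1,\dots,K_m \subset \{t>0\}$, whose interiors cover $K'$, and data $U_l$, $\theta_l$, $O_l$ as in that lemma. For every $s \in K_l$ they satisfy:
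\begin{itemize}
\item $U_l$ contains the ball of radius $2\e$ around $f_s(0)$;
\item $(r,f_s(re^{i\theta_l})) \in O_l$ for $0 \le r \le \infty$.
\end{itemize}
The last condition is open in $\theta_l$, so we can assume that $\theta_1>\dots>\theta_m>0$. Let $\Gamma_l \subset \pu$ be the union of the closed rays from $0$ to $\infty$ with arguments $0,\theta_{l+1},\dots,\theta_m$.\\
For $\mu>0$ consider the open subset of $K \times \pu \times X$
$$\cN=\{(s,z,y') \mid \dist(y',f_s(z))<\mu\} \cup \{(s,z,y') \mid |z|<\mu,\ \dist(y',f_s(0))<2\e\}.$$
We fix $\mu$ so small that every $(s,z,y') \in \cN$ satisfies
\begin{gather}
\dist(y',f_s(z))<3\e, \label{N1}\\
(r,y') \in O_l \quad \text{if } s \in K_l \text{ and } z=re^{i\theta_l}. \label{N2}
\end{gather}
Choose continuous functions $\chi_l \ge 0$, supported in the interior of $K_l$, whose sum is at most one and equals one on $K'$. Let $y_l(s)$ be the point at the fraction $\chi_1(s)+\dots+\chi_l(s)$ of the shortest geodesic from $f_s(0)$ to $y(s)$.\\
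Starting from $F^0_s=f_s$, we will construct families $F^l_s$ of based $2$-free morphisms such that
\begin{equation}\label{ind}
F^l_s(0)=y_l(s), \quad F^l_s(t(s))=f_s(t(s)), \quad (s,z,F^l_s(z)) \in \cN \ \text{ for } z \in \Gamma_l.
\end{equation}
By (\ref{N1}), the family $F^m_s$ has the required properties. Assume that $F^{l-1}_s$ has been constructed; we denote it simply by $F_s$.\par
\medskip
{\em Step 2. A family of nodal curves.} Let
$$S=\{(\sigma,\tau,\omega,t) \in \C^4 \mid \omega \ne 0,\ t \ne \sigma\omega\}.$$
Denote by $\zeta$ a coordinate on $\pu$. Let $\cC \to S$ be the blow-up of $\pu \times S$ along the disjoint subvarieties $\{\sigma=0,\ \zeta=\infty\}$ and $\{\tau=0,\ \zeta=\omega\}$. The functions
$$z=\sigma\zeta, \qquad w=\frac{\tau}{\zeta-\omega}$$
are morphisms $\cC \to \pu$, and they satisfy $(z-\sigma\omega)w=\sigma\tau$. If $\sigma\tau \ne 0$, then $z$ identifies the fiber with $\pu$. If $\sigma\tau=0$, then $(z,w)$ maps the fiber onto the union of the two lines $\{w=0\}$ and $\{z=\sigma\omega\}$. This map is an isomorphism unless $\sigma=\tau=0$, in which case it contracts the middle one of three components.\\
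The conditions $\zeta=0$, $z=t$ and $z=\infty$ define sections $P_0$, $P_t$ and $P_\infty$ which avoid the nodes. Put $\cD=P_0+P_t+P_\infty$. The function $z$ maps $\cD$ isomorphically onto the divisor $\{0\}+\{t\}+\{\infty\}$ of $\pu \times S$. Indeed, where $t \ne 0$ the three sections are disjoint on both sides, and where $\sigma \ne 0$ the function $z$ is an isomorphism near $\cD$. Hence
\begin{equation}\label{base}
\Hom_S(\cD,X \times S)=S \times_{\A^1} E,
\end{equation}
where $\A^1$ is the $t$-line and $E \to \A^1$ is the smooth scheme which parametrizes the morphisms $\{0\}+\{t\}+\{\infty\} \to X$.\par
\medskip
{\em Step 3. Attaching a curve.} We denote by $g$, $q$ and $r_0$ the objects associated with $U_l$ and $O_l$. Choose $r_1 \in (0,r_0)$ such that $F_s(z) \in U_l$ for $|z| \le r_1$ and $s \in K_l$. Since $F_s(\infty)=x$ and $(\infty,x) \in O_l$, we can choose $\rho>r_1$ such that
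$$(\rho,F_s(\rho e^{i\theta_l})) \in O_l \qquad \text{for {\em every} } s \in K.$$
Let $\vartheta\colon [0,\rho] \to [\theta_l,\pi]$ be continuous, with $\vartheta(0)=\pi$ and $\vartheta=\theta_l$ on $[r_1,\rho]$. Let $\beta\colon K \to [-1,\rho]$ be continuous, equal to $-1$ on $\supp \chi_l$ and to $\rho$ outside $K_l$. Put
$$\sigma=\max(\beta,0), \qquad \tau=\max(-\beta,0), \qquad \omega=e^{i\vartheta(\sigma)}.$$
Together with $t$, these functions of $s$ define a map $K \to S$: the number $\omega$ is not a positive real, and $t>0$ where $\sigma=0$. We have $\sigma\tau=0$ identically.\\
Moreover $(\sigma,F_s(\sigma\omega)) \in O_l$ for all $s$. For $s \notin K_l$ this is the choice of $\rho$. For $s \in K_l$ it follows from (\ref{N2}) and (\ref{ind}) if $\sigma \ge r_1$, and from the choice of $r_1$ otherwise. So we can define
$$h_s=\begin{cases} q_{\sigma,\,F_s(\sigma\omega)} & \text{if } \beta(s) \ge 0,\\ g_{\tau,\,y_{l-1}(s),\,y_l(s)} & \text{if } \beta(s) \le 0.\end{cases}$$
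The two formulas agree for $\beta(s)=0$, because $y_l(s)=y_{l-1}(s)$ whenever $\beta(s) \ne -1$. In both cases $h_s(0)=F_s(\sigma\omega)$.\\
We obtain a morphism $u_s$ from the corresponding fiber of $\cC$ to $X$, equal to $F_s(z)$ where $w=0$ and to $h_s(w)$ where $z=\sigma\omega$. This gluing is algebraic in the data $(\sigma,\tau,\omega,t,F_s,h_s)$, so $s \mapsto u_s$ is a continuous map $K \to \Hom_S(\cC,X \times S)$. It has the following three properties.\par
\smallskip
(i) {\em $u_s(P_0)=y_l(s)$, $u_s(P_t)=f_s(t(s))$ and $u_s(P_\infty)=x$.} At $P_t$ and $P_\infty$ we have $w=0$, and the same is true at $P_0$ if $\tau=0$. If $\tau>0$, then $\omega=-1$ and $w(P_0)=\tau$, and we use part (b) of Lemma (\ref{local}).\par
\smallskip
(ii) {\em $H^1(u_s^*T_X(-\cD))=0$.} Let $C_0$ be the strict transform of the $\zeta$-line. If $\sigma \ne 0$, then $u_s|_{C_0}$ is $2$-free and $\cD$ has degree three on $C_0$. If $\sigma=0$, then $u_s|_{C_0}$ is free, possibly constant, and $\cD$ has degree one on $C_0$. In both cases the restriction of the bundle to $C_0$ has no $H^1$. The other components are disjoint. On each of them $u_s$ is $2$-free, there is one node, and $\cD$ has degree at most two. Hence the kernel of the restriction to $C_0$ has no $H^1$ either.\par
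\smallskip
(iii) {\em At each point $P$ of the fiber such that $z(P)$ and $\zeta(P)$ lie in $\Gamma_l$, we have $(s,z(P),u_s(P)) \in \cN$.} If $w(P)=0$ this is the inductive hypothesis. Otherwise $\tau>0$, since $\omega \notin \Gamma_l$. Then $\sigma=0$, $\omega=-1$ and $z(P)=0$, and $|w(P)|=\tau/|\zeta(P)+1| \le 1$. By part (c) of Lemma (\ref{local}) we get $\dist(u_s(P),f_s(0))<\e+\delta<2\e$.\par
\medskip
{\em Step 4. Smoothing.} By (ii) and Proposition (\ref{smooth}), restriction to $\cD$ is a submersion near the points $u_s$. We deform the restrictions $u_s|_\cD$ inside (\ref{base}) by replacing $(\sigma,\tau)$ with $(\sigma+\eta,\tau+\eta)$, while $\omega$, $t$ and the point of $E$ are kept fixed. By Lemma (\ref{micro}) this lifts to a deformation $u_{s,\eta}$ for small $\eta \ge 0$.\\
For $\eta>0$ the source is identified with $\pu$ by $z$, and we put $F^l_s=u_{s,\eta} \circ z^{-1}$. By (i) these morphisms have the required values at $0$, $t(s)$ and $\infty$. Properties (ii) and (iii) persist for small $\eta$, uniformly in $s$, by semicontinuity and compactness. The first says that $F^l_s$ is $2$-free. The second is the last condition in (\ref{ind}), because $z=(\sigma+\eta)\zeta$ and $\Gamma_l$ is invariant under positive dilations.
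\end{proof}

\begin{proposition}\label{lift}
Let $j \ge 0$, and let $\gamma_s\colon [0,1] \to X$, $s \in D^j$, be a family of paths which are constant for $s$ near $\partial D^j$. Put $t(s)=1-|s|$. There is a family $(f_s)_{s \in D^j}$ of based $2$-free morphisms such that the family of paths
$$v \longmapsto f_s(v\,t(s)), \qquad v \in [0,1],$$
is homotopic to $(\gamma_s)$ by a homotopy which fixes all endpoints and is stationary over $\partial D^j$.
\end{proposition}

\begin{proof}
Take any based $2$-free morphism $h$. The map $s \mapsto \gamma_s(1)$ is homotopic to the constant map with value $h(0)$. We divide a homotopy into steps of size at most $\delta$ and apply Lemma (\ref{move}) to each of them, with the constant function $1$ in the role of $t$. This gives based $2$-free morphisms $h_s$ with $h_s(0)=\gamma_s(1)$. Put
$$f^0_s(z)=h_s\big(z(z-t(s))\big).$$
These morphisms are based and $2$-free, and $f^0_s(0)=f^0_s(t(s))=\gamma_s(1)$. The loops $v \mapsto f^0_s(v\,t(s))$ are contracted by $h_s(\lambda\, t(s)^2v(v-1))$, $\lambda \in [0,1]$.\\
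Choose $1=v_0>v_1>\dots>v_m=0$ such that all the arcs $\gamma_s([v_{i+1},v_i])$ have diameter at most $\delta$. Repeated use of Lemma (\ref{move}) gives families $f^i_s$ with
$$f^i_s(0)=\gamma_s(v_i), \qquad f^i_s(t(s))=\gamma_s(1),$$
and with $f^{i+1}_s$ at distance less than $3\e$ from $f^i_s$ on $[0,1]$.\\
Join the successive paths $v \mapsto f^i_s(v\,t(s))$ by shortest geodesics. In the resulting homotopy the final point is fixed, while the initial point runs backwards along the broken geodesic $\tilde\gamma_s$ with vertices $\gamma_s(v_i)$. So the path defined by $f^m_s$ is homotopic, with fixed endpoints, to $\tilde\gamma_s$ followed by the loop defined by $f^0_s$, and hence to $\gamma_s$. All these homotopies are continuous in $s$ and stationary over $\partial D^j$, so we can take $f_s=f^m_s$.
\end{proof}

\section{The connectedness theorem}

We can now combine the two parts. We keep the notation of Section (3), and we set $Z_\Delta=\f^{-1}(\Delta)$ and
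$$P=\{(\xi,\gamma) \mid \xi \in Z,\ \gamma\colon [0,1] \to X \text{ continuous},\ \f(\xi)=(\gamma(0),\gamma(1))\}.$$
We regard $Z_\Delta$ as the subspace of $P$ on which $\gamma$ is constant.

\begin{theorem}\label{paths}
If $Z$ is a local complete intersection, then $(P,Z_\Delta)$ is $k$-connected. If $Z$ is normal and irreducible, then $(P,Z_\Delta)$ is $\min(1,k)$-connected.
\end{theorem}

\begin{proof}
For each component $R$ there is a map of pairs
$$\Phi\colon (W,W_0) \longrightarrow (P,Z_\Delta), \qquad (f,t,\xi) \longmapsto (\xi,\ v \mapsto f(vt)).$$
Let $s \mapsto (\xi_s,\gamma_s)$ be a map $(D^j,\partial D^j) \to (P,Z_\Delta)$, with $j$ in the stated range. After a homotopy we can assume that it sends a neighborhood of $\partial D^j$ into $Z_\Delta$. Let $f_s$ and $t(s)$ be as in Proposition (\ref{lift}). The morphisms $f_s$ lie in a single component $R$, and our map is homotopic to $\Phi \circ \kappa$, where
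$$\kappa\colon (D^j,\partial D^j) \longrightarrow (W,W_0), \qquad \kappa(s)=(f_s,t(s),\xi_s).$$
If $Z$ is a local complete intersection, then $\kappa$ can be deformed into $W_0$ by part (a) of Proposition (\ref{gc}). This proves the first assertion.\par
\smallskip
Assume now that $Z$ is normal and $j \le 1$. The interior of $D^j$ is mapped into the open set $W^\circ \subset W$ where $f$ is $2$-free and $t \ne 0$. By Proposition (\ref{smooth}), $W^\circ$ is smooth over $Z$, hence normal. So, on the interior of $D^j$, the map $\kappa$ lifts to the normalization $W'$ of one irreducible component of $W$. Since $W' \to W$ is finite, a lifting of a path over an open interval extends to the endpoints. We conclude by part (b) of Proposition (\ref{gc}).
\end{proof}

\begin{proof}[Proof of Theorem (\ref{main})]
The projection $P \to Z$ is the pull-back of the fibration of free paths over $X \times X$, whose fiber is the homotopy fiber of $\Delta \to X \times X$. Suppose that $(P,Z_\Delta)$ is $k'$-connected. Then the map from the homotopy fiber of $Z_\Delta \to Z$ to that of $\Delta \to X \times X$ is $k'$-connected. In other words
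$$\pi_i(Z,Z_\Delta) \longrightarrow \pi_i(X \times X,\Delta)$$
is bijective for $i \le k'$ and surjective for $i=k'+1$. With $k'=k$ this is (3).\\
For (1) and (2) we can replace $Z$ with the normalization of one of its irreducible components. If $k \ge 0$, then $(P,Z_\Delta)$ is $0$-connected and $P \ne \emptyset$, so $Z_\Delta \ne \emptyset$. If $k \ge 1$ we can take $k'=1$. Since $X$ is simply connected, $\pi_1(Z,Z_\Delta)$ is then trivial, which means that $Z_\Delta$ is connected and that $\pi_1(Z_\Delta) \to \pi_1(Z)$ is onto.\\
The last assertion of the theorem is the case $T=X$ in the definition of $k$.
\end{proof}

\begin{corollary}\label{relative}
Let $A \subset X$ be a closed local complete intersection of pure codimension $a \ge 1$. Let $h\colon Y \to X$ be a finite morphism, where $Y$ is a local complete intersection of pure dimension $n-b$. Then, for $i \ge 1$, the map
$$\pi_i(Y,h^{-1}(A)) \longrightarrow \pi_i(X,A)$$
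is bijective for $i<\iota-a-b$ and surjective for $i=\iota-a-b$.
\end{corollary}

\begin{proof}
Take $Z=Y \times A$, so that $c=a+b$ and $Z_\Delta=h^{-1}(A)$. The projection $P \to Y$ is the pull-back of the fibration over $X$ formed by the paths which end in $A$. We compare homotopy fibers as in the previous proof.
\end{proof}

\begin{proof}[Proof of Theorem (\ref{barth})]
We can assume that $a \ge 1$. The first assertion is Corollary (\ref{relative}) with $Y=A$. If $2a \le \iota-3$, the pair $(X,A)$ is $3$-connected. So $A$ is simply connected and $H^2(X,\Z) \simeq H^2(A,\Z)$. To conclude, note that $\pic(X)=H^2(X,\Z)$ and that $\pic(A)$ injects into $H^2(A,\Z)$.
\end{proof}

\section{Subvarieties, coverings and linear subspaces}

In the first four corollaries $X$ is a Fano manifold of dimension $n$ and pseudoindex $\iota$. Once Theorem (\ref{main}) is available, they follow by the arguments used for $\proj^n$ in the quoted papers.

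\begin{corollary}\label{meet}
Let $A,B \subset X$ be irreducible closed subvarieties of codimensions $a$ and $b$. If $a+b \le \iota-1$, then $A \cap B$ is not empty. If $a+b \le \iota-2$, it is connected.
\end{corollary}

\begin{proof}
We can assume that $A \ne X$, and we apply Theorem (\ref{main}) to $A \times B$.
\end{proof}

\begin{example}
The first bound is attained in Picard number one with $n/\iota$ arbitrarily large. The Grassmannian $\G(r,m)$ of $r$-planes in $\proj^m$ has $\iota=m+1$. The $r$-planes through a point, and those contained in a hyperplane missing that point, form disjoint subvarieties of codimensions $m-r$ and $r+1$.\\
It is also attained by non-homogeneous manifolds. Let $X$ be a smooth hyperplane section of $\G(1,s+2)$ with $s \ge 2$ even, as in case (6) of \cite[Theorem 1.1]{NO}; here $\iota=s+2$. The skew form which defines $X$ has a one-dimensional kernel. The lines through the corresponding point, and the isotropic lines in a hyperplane missing it, form disjoint subvarieties of codimensions $s$ and $2$.
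\end{example}

\begin{corollary}$($cf. \cite{FH}$)$
Let $Y$ be an irreducible projective variety of dimension $n-a$, with $0<2a \le \iota-2$. Then every unramified morphism $Y \to X$ is a closed embedding.
\end{corollary}

\begin{proof}
By Theorem (\ref{main}), $Y \times_X Y$ is connected. The diagonal of $Y$ is open and closed in it, so the morphism is injective.
\end{proof}

\begin{corollary}$($cf. \cite{GL}$)$
Let $Y \to X$ be a finite surjective morphism of degree $d$, with $Y$ normal and irreducible. Then at some point of $Y$ the local degree is at least $\min(d,\iota)$. If $d<\iota$, then $Y$ has no non-trivial connected finite \'etale cover.
\end{corollary}

\begin{proof}
Let $Y_l$ be the closed set where the local degree exceeds $l$. We show that $Y_l$ contains an irreducible subvariety $S$ of codimension $l$, for $1 \le l<\min(d,\iota)$; recall that $\iota \le n+1$. For $l=1$ this follows from purity of the branch locus, since $X$ is simply connected.\\
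Assume that $S \subset Y_l$ is given and that $l+1<\min(d,\iota)$. If $S \subset Y_{l+1}$ we take a divisor in $S$. Otherwise, let $S'$ be the normalization of $S$. By Theorem (\ref{main}), $S' \times_X Y$ is connected. The graph $\Gamma$ of $S' \to Y$ is one of its irreducible components, and it is not the only one, because $l+1<d$. So $\Gamma$ meets the union $\Gamma'$ of the other components.\\
Now $S' \times_X Y$ is locally defined by $n$ equations in the normal variety $S' \times Y$. Grothendieck's local connectedness theorem \cite[XIII.2.1]{Gr} then gives $\dim (\Gamma \cap \Gamma') \ge \dim S-1$. By the additivity of local degrees, $\Gamma \cap \Gamma'$ is mapped into $Y_{l+1}$, which completes the induction.\\
Finally, let $d<\iota$ and let $Y' \to Y$ be a non-trivial connected finite \'etale cover. The local degrees of $Y' \to X$ are at most $d$, which contradicts the first assertion.
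\end{proof}

The next statement is due to Tango \cite{Ta} for projective spaces, and to Naldi and Occhetta \cite{NaO} for Grassmannians.

\begin{corollary}
If $m+1<\iota$, then every morphism $X \to \G(r,m)$ is constant.
\end{corollary}

\begin{proof}
A non-constant morphism gives an exact sequence $0 \to \mathcal S \to \Ol_X^{\oplus(m+1)} \to \mathcal Q \to 0$ with $c_1(\mathcal Q) \ne 0$. Let $a$ and $b$ be the largest integers such that $c_a(\mathcal S^*)$ and $c_b(\mathcal Q)$ are non-zero in rational cohomology. Then $a+b \le m+1$, and $c_a(\mathcal S^*)\,c_b(\mathcal Q)=0$ by Whitney's formula. The inverse images of general Schubert varieties represent these two classes and intersect properly. So they are non-empty and disjoint, contradicting Corollary (\ref{meet}).
\end{proof}

We end by returning to linear subspaces, with no assumption of nefness.

\begin{corollary}
Let $X \subset \proj^N$ be a smooth variety of dimension $n$ and Picard number one. Let $\Lambda \subset X$ be a linear subspace of dimension $s$, with $0<s<n$, and write $\det N_{\Lambda/X}=\Ol_\Lambda(e)$. If $s+e \ge 0$, then all the previous results hold for $X$ with $\iota=s+1+e$. If $s+1+e \ge 4(n-s)$, then $X$ is a linear space.
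\end{corollary}

\begin{proof}
Let $H$ be the hyperplane class. By adjunction $-K_X$ is numerically equivalent to $(s+1+e)H$. As $X$ contains lines, the first assertion follows.\\
Put $a=n-s$ and assume that $\iota \ge 4a$. By Theorem (\ref{barth}) the restriction $H^{2a}(X,\Z) \to H^{2a}(\Lambda,\Z)$ is injective, so $[\Lambda]=\lambda H^a$ for some integer $\lambda$. Intersecting with $H^s$ we get $1=\lambda \deg X$.
\end{proof}

\end{document}
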